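\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\seq}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ap}{\operatorname{ap}}
\newcommand{\dist}{\operatorname{dist}}

\title{Arithmetic progressions and the size of $(k,L)$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
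\maketitle

\begin{abstract}
Let $m(n,k,L)$ be the largest number of $k$-element subsets of an $n$-element set whose pairwise intersections all have size in $L$. We prove that, if $k\to\infty$ and $n\ge k^{1+\delta}$ for a fixed $\delta>0$, then for every $L$
\[
m(n,k,L)=(n/k)^{\ap(k,L)+o(k)}.
\]
Here $\ap(k,L)$ is the length of the longest arithmetic progression in $L$ whose continuation passes through $k$.

We also prove a conjecture of Brakensiek, Gopi and Guruswami. It implies that, if $L$ avoids the residue class of $k$ modulo a fixed and possibly composite integer, then the exponent of $m(n,k,L)$ is at most $k^{o(1)}$.
\end{abstract}

\section{Introduction}

We write $[n]=\{1,\ldots,n\}$. A \emph{code} is a nonempty set $\mc F\seq[q]^k$. Its elements are \emph{words}, and $\dist(x,y)$ is the number of coordinates in which the words $x$ and $y$ differ.

The subject of this paper is the problem of Deza, Erd\H os and Frankl~\cite{DEF} on families with prescribed intersection sizes.

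\begin{definition}
Let $n\ge k\ge1$ and $L\seq\{0,\ldots,k-1\}$. A \emph{$(k,L)$-system} is a family of $k$-sets in which $|F\cap F'|\in L$ for any two distinct members $F,F'$. The largest size of such a family on $[n]$ is denoted by $m(n,k,L)$.
\end{definition}

The bound $m(n,k,L)\le\binom{n}{|L|}$ of Ray-Chaudhuri and Wilson~\cite{RW} holds for all $n$, but it is often very far from the truth. For fixed $k$ and $n\to\infty$, F\"uredi~\cite{Fur83,Fur91} reduced the problem to intersection-closed families on $k$ points. His reduction gives $m(n,k,L)=O_k(n^{\rk(k,L)})$, where $\rk(k,L)$ is the largest rank of such a family whose proper members have sizes in $L$. Recently, Kupavskii and Terekhov~\cite{KT} proved that the exponent $\alpha(k,L)=\lim_{n\to\infty}\log_n m(n,k,L)$ exists, and expressed it through almost entropic matroids.

The exact value of the exponent is hard to find. Every rational number that is at least $1$ occurs~\cite{Fra}. F\"uredi's conjecture that $\lceil\alpha(k,L)\rceil=\rk(k,L)$ was disproved by Tokushige~\cite{Tok}. The linear programming formula proposed in~\cite{KT} was disproved by Shimizu and Tokushige~\cite{ST}.

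Much less is known when $n$ is not huge compared with $k$. F\"uredi's reduction loses a factor that is doubly exponential in $k$, and this cannot be avoided~\cite{JJSW}. The strong results in this range concern special sets $L$, such as unions of residue classes modulo a prime~\cite{FW} or the complement of one value~\cite{FR,KL}. Closest in spirit to our work is a theorem of Mubayi and R\"odl~\cite{MR}. It bounds a non-uniform family in terms of the longest run of consecutive permitted intersection sizes.

We show that, up to lower order terms in the exponent, the answer for every $L$ is given by one elementary parameter.

\begin{definition}
Let $\ap(k,L)$ be the largest $s$ for which there are integers $j,d\ge1$ with
\[
k-jd,\ \ k-(j+1)d,\ \ \ldots,\ \ k-(j+s-1)d\ \in L .
\]
\end{definition}

The main result of the paper is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $C$ such that, for all $k\ge C$, all $n\ge k(\log k)^C$ and all $L\seq\{0,\ldots,k-1\}$,
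\[
4^{-k}\,(n/k)^{\ap(k,L)}\le m(n,k,L)\le (n/k)^{\ap(k,L)+\eps k}.
\]
\end{theorem}

The lower bound comes from a code in which every coordinate is repeated $d$ times. The upper bound is deduced from a statement on distance sets. By Delsarte's inequality~\cite{Del}, a code of size $q^r$ over a large alphabet has at least about $r$ distinct distances. We show that this many distances can always be found in a single progression.

\begin{theorem}\label{thm:codes}
For every $\eps>0$ there is $C$ such that the following holds for $k\ge C$ and $q\ge(\log k)^C$. For every code $\mc F\seq[q]^k$ there is an integer $g\ge1$ such that at least $\log_q|\mc F|-\eps k$ consecutive positive multiples of $g$ occur as distances in $\mc F$.
\end{theorem}

Theorem~\ref{thm:main} has the following consequences.
\begin{itemize}
\item Letting $n\to\infty$ first, we get $\alpha(k,L)=\ap(k,L)+o(k)$, uniformly in $L$.
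\item If a single size $t$ is forbidden, then $\ap(k,L)=\max(t,k-t-1)$, which is the exponent found by Frankl and F\"uredi~\cite{FF}. The theorem gives the corresponding asymptotic answer for any set of forbidden sizes.
\item Let $L$ be a union of residue classes modulo a fixed $M$, not necessarily a prime power. If $L$ contains the class of $k$, then $m(n,k,L)=(n/k)^{k/g+o(k)}$, where $g$ is the least divisor of $M$ such that $L$ contains all sizes congruent to $k$ modulo $g$. Otherwise $m(n,k,L)=(n/k)^{o(k)}$. Indeed, any $M$ consecutive multiples of $d$ meet all multiples of $\gcd(d,M)$ modulo $M$.
\end{itemize}

When $L$ misses the class of $k$, we can say much more about the exponent. For a prime power $M$ it is at most $M-1$, by the work of Frankl and Wilson~\cite{FW}; see also~\cite{NSZ}. For all other $M$ it is unbounded~\cite{BBR,Gro}. Brakensiek, Gopi and Guruswami~\cite{BGG} conjectured, in the language of polynomials, that the rank is nevertheless at most $k^{o(1)}$, and proved a fractional version of this. We prove their conjecture.

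\begin{theorem}\label{thm:mod}
Fix $M\ge2$. Let $\mc M$ be an intersection-closed family on a $k$-element set $U$ with $U\in\mc M$. If no member other than $U$ has size congruent to $k$ modulo $M$, then $\rk(\mc M)\le k^{o(1)}$. Consequently, $\alpha(k,L)\le k^{o(1)}$ whenever no element of $L$ is congruent to $k$ modulo $M$.
\end{theorem}

By~\cite{BGG}, it follows that Horn satisfiability on $n$ variables with a global constraint modulo any fixed $M$ can be solved in time $\exp(n^{o(1)})$.

\paragraph{Proof method}
As in~\cite{KT}, we pass from a family to a polymatroid. Entropy alone cannot detect an exact intersection size, and for small $n$ no intersection-closed structure is available. We therefore attach an approximate polymatroid to each individual word, in the spirit of the analogy between entropy and Kolmogorov complexity~\cite{HRSV}. It is used only to locate distances up to $o(k)$.

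Exactness comes from two other sources. The first is a dichotomy: either the points of a family can be glued into atoms, or its distances take all residues that the existing atoms allow. Here we use spread families~\cite{ALWZ,KZ} and a bounded-size substitute for F\"uredi's reduction. Atomic structure was derived from divisibility, in a different setting, in~\cite{GST}. The second source is additive. On each of several disjoint blocks of coordinates, Delsarte's argument gives a dense set of distances, and the sum of these sets contains a long progression by a theorem of Lev~\cite{Lev}.

\paragraph{Paper structure}
Section~\ref{sec:prelim} contains the tools that we use. In Section~\ref{sec:lower} we prove the lower bound and reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:codes}. The dichotomy is proved in Section~\ref{sec:atoms}, and the polymatroid of a word is studied in Section~\ref{sec:profiles}. They are combined in Section~\ref{sec:upper} to prove Theorem~\ref{thm:codes}. Section~\ref{sec:bgg}, which relies only on Section~\ref{sec:closure}, proves Theorem~\ref{thm:mod}. Open questions are collected in Section~\ref{sec:discussion}.

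\section{Preliminaries}\label{sec:prelim}

\subsection{Closure systems}\label{sec:closure}

A \emph{closure system} on a finite set $U$ is an intersection-closed family $\mc M\seq2^U$ containing $U$. Its members are called \emph{flats}, and $\cl(X)$ is the smallest flat containing $X$. The \emph{rank} $\rk(\mc M)$ is the least size of a set $X$ with $\cl(X)=U$.

The \emph{classes over $X$} are the equivalence classes of the relation $\cl(X\cup\{u\})=\cl(X\cup\{v\})$ on $U\sm\cl(X)$. The complement of a flat containing $X$ is a union of classes over $X$. If $X\seq X'$, then every class over $X'$ is also such a union. For a function $\omega$ from $U$ to an abelian group, we write $\omega(X)=\sum_{u\in X}\omega(u)$.

\begin{lemma}\label{lem:class}
Let $P$ be a class over a flat $H$, and let $G\seq U$ satisfy $\omega(P\cap G)\ne0$. Then $\omega(G\sm Q)\neq0$ for some flat $Q\supseteq H$.
\end{lemma}
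\begin{proof}
Put $K=\cl(H\cup P)$. A point of $K$ is outside $P$ exactly when it lies in a flat $Q$ with $H\seq Q\subsetneq K$. Thus $\mathbf 1_P=\mathbf 1_K\prod_Q(1-\mathbf 1_Q)$, where the product is over these flats and is nonempty. Expanding it gives $\mathbf 1_P=\sum c_Q\mathbf 1_Q$, a sum over flats containing $H$ with integer coefficients and $\sum c_Q=0$. Hence $\omega(P\cap G)=-\sum c_Q\,\omega(G\sm Q)$.
\end{proof}

\subsection{Spread families}

For a family $\mc G$, put $\mc G(X)=\{F\sm X: X\seq F\in\mc G\}$. A nonempty family $\mc G$ is \emph{$R$-spread} if $|\mc G(X)|\le R^{-|X|}|\mc G|$ for all $X$. If $X$ maximizes $|\mc G(X)|R^{|X|}$ among the supersets of a given subset of a member, then $\mc G(X)$ is $R$-spread. A subfamily that contains a proportion $c$ of an $R$-spread family is $cR$-spread.

\begin{theorem}[\cite{ALWZ,FKNP}]\label{thm:spread}
There is an absolute constant $C_0$ with the following property. If $k\ge2$ and $\mc G$ is a $(C_0\log k)$-spread family of sets of size at most $k$, then a uniformly random subset of the ground set contains a member of $\mc G$ with probability greater than $1/2$.
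\end{theorem}

\subsection{Distances and sumsets}

We need Delsarte's bound for distances measured from a single word.

\begin{lemma}\label{lem:delsarte}
In a code $\mc P\seq[q]^V$, at most $2^{|V|}q^s$ words have at most $s$ distinct distances to the other words.
\end{lemma}
\begin{proof}
For such a word $p$, consider the function $y\mapsto\prod_t(\dist(p,y)-t)$, where $t$ runs over the distances from $p$ to the other words. On $\mc P$ it is nonzero only at $p$, so these functions are linearly independent. Each is a combination of functions of at most $s$ coordinates, and such combinations form a space of dimension at most $2^{|V|}q^s$.
\end{proof}

\begin{theorem}[Lev, \cite{Lev}]\label{thm:lev}
Let $Q\ge1$, $N\ge3$ and $\ell\ge2\lceil(Q-1)/(N-2)\rceil$ be integers. Let $D_1,\ldots,D_\ell\seq\{0,\ldots,Q\}$ have at least $N$ elements each, and suppose that none of them lies in an arithmetic progression with difference greater than $1$. Then $D_1+\dots+D_\ell$ contains $\ell(N-1)$ consecutive integers.
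\end{theorem}

\begin{corollary}\label{cor:lev}
Let $0<\sigma\le1$, $\ell=\lceil12/\sigma^2\rceil$ and $M=\lceil2/\sigma\rceil!$, and let $\beta$ be large in terms of $\sigma$. Let $D_1,\ldots,D_\ell\seq[0,\beta]$ be sets of integers, each containing $0$ and having at least $\sigma\beta$ elements. Then $D_1+\dots+D_\ell$ contains all multiples of $M$ in some interval $I\seq[0,\ell\beta]$ of length $2\beta$.
\end{corollary}
\begin{proof}
The greatest common divisor of each $D_i$ is at most $2/\sigma$. So at least $6/\sigma$ of the sets have the same greatest common divisor $d$, and $d\mid M$. Divide these sets by $d$ and apply Theorem~\ref{thm:lev} with $Q=\lfloor\beta\rfloor$ and $N=\lceil\sigma\beta\rceil$. Their sum contains at least $3\beta$ consecutive multiples of $d$. From each remaining set we take $0$.
\end{proof}

\section{Lower bound and reduction to codes}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:codes}]
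Put $s=\ap(k,L)$. For the lower bound we may assume that $s\ge1$. Take $j$ and $d$ from the definition of $s$, and put $N=j+s-1$ and $q=\lfloor n/k\rfloor$.

A word of $[q]^N$ agrees in at least $s$ coordinates with at most $2^Nq^{N-s}$ words. So a greedy choice gives a code of size at least $2^{-k}q^s$ in which distinct words agree in at most $s-1$ coordinates. Replace each pair (coordinate, symbol) by its own set of $d$ points, and add $k-Nd$ common points to every word. We obtain $k$-sets on at most $kq\le n$ points. Their intersection sizes have the form $k-id$ with $j\le i\le N$, and so lie in $L$. This proves the lower bound.

For the upper bound, put $q=\lceil n/k\rceil$ and partition $[kq]$ at random into $k$ parts of size $q$. A given $k$-set meets every part with probability $q^k/\binom{kq}{k}\ge e^{-k}$. Hence there is a code in $[q]^k$ of size at least $e^{-k}m(n,k,L)$ in which $k-\dist(x,y)\in L$ for all $x\neq y$. Theorem~\ref{thm:codes}, applied with $\eps/2$, gives $m(n,k,L)\le e^kq^{s+\eps k/2}$. This is at most $(n/k)^{s+\eps k}$ when $C$ is large.
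\end{proof}

\section{Atoms and residues}\label{sec:atoms}

If every member of a uniform family consists of a common core and of atoms with sizes divisible by $g$, then all the numbers $|F\sm F'|$ are divisible by $g$. The next theorem says that, in a large subfamily, there is no other obstruction modulo $M$.

\begin{theorem}\label{thm:atoms}
For every integer $M\ge1$ and every $\eta\in(0,1]$ there is $C$ with the following property. Let $k\ge C$ and $q\ge(\log k)^C$. Let $\mc B$ be a nonempty family of sets of the same size, at most $k$, on at most $qk$ points. Then there are a subfamily $\mc B'$ with $|\mc B'|\ge q^{-\eta k}|\mc B|$, a divisor $g$ of $M$, a set $Z$ (the \emph{core}), and pairwise disjoint sets outside $Z$ (the \emph{atoms}), such that
\begin{enumerate}[(i)]
\item the size of every atom is divisible by $g$, and every member of $\mc B'$ is the union of $Z$ and some atoms;
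\item for every multiple $c$ of $g$ there are $F,F'\in\mc B'$, possibly equal, with $|F\sm F'|\equiv c\pmod M$ and $|F\cap F'|\le|Z|+C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $t\ge M$ so large that $D=\lceil20tM/\eta\rceil$ satisfies $DM^2<t^2$. Put
\[
\zeta=\frac{\eta}{8M},\qquad R=q^{\eta/4},\qquad R_1=q^{\eta/8}.
\]
Implied constants depend only on $M$ and $\eta$, and $C$ is taken large enough for all estimates below.

We start with an empty core and with singletons as atoms, and work in rounds. In each round we pass to subfamilies, move atoms to the core, or merge atoms. We keep writing $\mc B$ for the current family, with the core deleted from all members. Atoms that lie in no member are discarded.

\medskip\noindent\emph{Step 1: spreadness.}
Choose $X$ maximizing $|\mc B(X)|R^{|X|}$. By maximality, $X$ is a union of atoms. Pass to $\mc B(X)$ and add $X$ to the core. The family is now $R$-spread, and its size has dropped by a factor of at most $R^{|X|}$. Over all rounds, these factors multiply to at most $R^k$.

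\medskip\noindent\emph{Step 2: rare atoms.}
For a prime power $a\mid M$, call an atom \emph{$a$-odd} if $a$ does not divide its size. The number of $a$-odd atoms in a member is $0$, or lies in $(0,\zeta k]$, or exceeds $\zeta k$. Losing a factor of $3^M$, we may assume that, for each $a$, all members fall in the same case.

Suppose that the middle case occurs for some $a$. There are at most $(eq/\zeta)^{\zeta k}\le q^{2\zeta k}$ possible sets of $a$-odd atoms in a member. Keep the members with the most popular set, move it to the core, and begin a new round. No $a$-odd atom will appear again, so this happens at most $M$ times, at a total cost of at most $q^{\eta k/4}$.

Otherwise, call $a$ \emph{active} if the last case occurs. Let $g$ be the least common multiple of the inactive prime powers dividing $M$. All atoms have size divisible by $g$, and $\mc B$ is $3^{-M}R$-spread.

\medskip\noindent\emph{Step 3: kernels.}
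Call $T$ a \emph{kernel} if $|T|\le D$ and $\mc B(T)$ has an $R_1$-spread subfamily. Every kernel is a union of atoms.

\begin{claim}\label{cl:kernels}
For any kernels $T,T'$ there are $F,F'\in\mc B$ with $F\cap F'=T\cap T'$.
\end{claim}
\begin{proof}
From the spread subfamily of $\mc B(T)$ delete the sets that meet $T'$, and vice versa. At most a proportion $D/R_1\le1/2$ is deleted, so both families remain $(R_1/2)$-spread. By Theorem~\ref{thm:spread}, some red--blue colouring of the ground set makes a set of the first family red and a set of the second family blue. Adding $T$ and $T'$ to these two sets gives $F$ and $F'$.
\end{proof}

Choose $F\in\mc B$ uniformly at random. For each active $a$, choose $t$ uniformly random $a$-odd atoms of $F$, all choices being independent given $F$. Call these atoms $b_1,\ldots,b_s$, where $s\le tM$, and let $B$ be their union.

\begin{claim}\label{cl:exists}
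With probability at least $3/4$ there is a kernel $T$ with $B\seq T\seq F$.
\end{claim}
\begin{proof}
Fix $B$, and let $\mc G$ consist of the members that contain $B$ but contain no such kernel. If $\mc G$ is nonempty, choose $T\supseteq B$ maximizing $|\mc G(T)|R_1^{|T|}$. Then $\mc G(T)$ is $R_1$-spread, so $|T|>D$. Hence
\[
|\mc G|\le|\mc G(T)|R_1^{|T|}\le(3^MR_1/R)^{|T|}|\mc B|\le q^{-\eta D/10}|\mc B|\le q^{-2tM}|\mc B|.
\]
There are at most $(qk)^s$ sequences $b_1,\ldots,b_s$, and each has probability at most $(\zeta k)^{-s}$ given $F$. So the probability of failure is at most $(q/\zeta)^{tM}q^{-2tM}\le1/4$.
\end{proof}

For every set $X$ that lies in a kernel, fix a kernel $\Phi(X)\supseteq X$. Given a kernel $T$, call $J\seq T$ a \emph{flat} if $T\cap\Phi(X)\seq J$ for all $X\seq J$. These sets form a closure system on $T$, and we denote its closure operator by $\cl_T$. Every flat satisfies $J=T\cap\Phi(J)$. So it is a union of atoms, and by Claim~\ref{cl:kernels} it is the intersection of two members of $\mc B$.

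For $|X|\le D$, let $\Lambda(X)$ be the set obtained from $X$ by repeating the following operation $D$ times: add to the current set all sets $\Phi(X')$ that are defined for its subsets $X'$. For $|X|>D$, put $\Lambda(X)=\varnothing$. Then $|\Lambda(X)|\le\Lambda_0$ for a constant $\Lambda_0$, and $\cl_T(X)\seq\Lambda(X)$ for every kernel $T\supseteq X$.

When the kernel $T$ of Claim~\ref{cl:exists} exists, choose it by a fixed rule. Put $B_i=\bigcup_{j\ne i}b_j$ and $H_i=\cl_T(B_i)$. Call $b_i$ \emph{isolated} if it is a class over $H_i$. If, for some outcome, $T$ exists and all $b_i$ are isolated, we go to Step~5. Otherwise we go to Step~4.

\medskip\noindent\emph{Step 4: merging.}
For a set $X$, define a graph $\Gamma(X)$ on the atoms by joining $b\ne b'$ when $b'\seq\Lambda(X\cup b)$ and $b\seq\Lambda(X\cup b')$. Its maximum degree is at most $\Lambda_0$, so we may fix a partition of its edges into $2\Lambda_0$ matchings.

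If $b_i$ is not isolated, then either $b_i\seq\Lambda(B_i)$, or $b_i$ has a neighbour in $\Gamma(B_i)$ that lies in $F$. The first event has probability at most $\Lambda_0/(\zeta k)$. Hence, for some $i$, the second has probability at least $1/(2s)$. Therefore, for a proportion at least $1/(4s)$ of the members $F$, there is a value of $B_i$ for which at least $\zeta k/(4s)$ atoms of $F$ have a neighbour in $F$. One of the matchings of $\Gamma(B_i)$ then has at least $c_0k$ edges inside $F$, where $c_0=\zeta/(16tM\Lambda_0)$. Losing a factor of $(qk)^{O(1)}$, we may assume that one matching serves all members.

Select each edge of this matching independently with probability $1/2$. Keep a member if all edges inside it are selected and no edge with exactly one end in it is selected. Each member is kept with probability at least $2^{-k}$, so we can fix a selection that keeps this proportion. Merge the two atoms of each selected edge, and begin a new round.

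Every surviving member now has at least $c_0k$ fewer atoms. So Step~4 occurs at most $1/c_0$ times, and we reach Step~5 after $O(1)$ rounds. The total loss is at most
\[
R^k\cdot q^{\eta k/4}\cdot 2^{O(k)}(qk)^{O(1)}\le q^{\eta k}.
\]

\medskip\noindent\emph{Step 5: residues.}
Fix an outcome in which all $b_i$ are isolated. For $u\in T$, put $I_u=\{i:u\notin H_i\}$. Form a random set $I$ by choosing, for each active $a$, exactly $M$ of the $t$ corresponding indices. The expected number of $u$ with $|I_u|\ge2$ and $I_u\seq I$ is at most $D(M/t)^2<1$. Fix $I$ for which there is no such $u$.

Let $G=T\cap\bigcap_{i\notin I}H_i$. This flat contains $b_i$ for every $i\in I$, and the sets $G\sm H_i$, $i\in I$, are pairwise disjoint. Suppose that $i\in I$ corresponds to $a$. Lemma~\ref{lem:class}, with $\omega\equiv1$ modulo $a$, gives a flat $Q_i\supseteq H_i$ such that $a$ does not divide the size of $V_i=G\sm Q_i$. The sets $V_i$ are disjoint, their sizes are multiples of $g$, and deleting any of them from $G$ leaves a flat.

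Choose sets $V_i$ one at a time, for as long as each choice enlarges the set $\Sigma$ of subset sums of their sizes modulo $M$. Fewer than $M$ sets are chosen, and $\Sigma$ is invariant under adding the size of any set that was not chosen. For every prime $p$ with $pg\mid M$, the largest power of $p$ dividing $pg$ is active. So some set that was not chosen has size not divisible by $pg$. It follows that $\Sigma$ consists of all multiples of $g$ modulo $M$.

Thus the sizes of flats cover all multiples of $g$ modulo $M$. Every flat has at most $D$ points and is the intersection of two members, and the size of the members is divisible by $g$. This proves (ii).
\end{proof}

\section{The polymatroid of a word}\label{sec:profiles}

In this section and the next we prove Theorem~\ref{thm:codes}. Fix $0<\eps<1/11$, and suppose that the theorem fails with $11\eps$ in place of $\eps$. Then there is a sequence of counterexamples $\mc F\seq[q]^k$ with
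\[
k\to\infty,\qquad \frac{\log q}{\log\log k}\to\infty,\qquad r:=\log_q|\mc F|>11\eps k .
\]
Asymptotic notation refers to this sequence. It may depend on $\eps$, but it is uniform in all words and sets. Note that $2^{O(k)}=q^{o(k)}$. Put $\sigma=\eps^2/3$, take $\ell$ and $M$ from Corollary~\ref{cor:lev}, and put $\beta=\eps k/\ell$.

For $S\seq[k]$ and $z\in[q]^S$, let $\mu(z)$ be the proportion of words $y\in\mc F$ whose restriction $y_S$ equals $z$. For $x\in\mc F$, define
\[
w_x(S)=-\log_q\mu(x_S).
\]
This function is monotone, with $w_x(\varnothing)=0$ and $w_x([k])=r$.

\begin{lemma}\label{lem:regular}
All but a proportion $2^{1-k}$ of the words $x\in\mc F$ satisfy, for all $S,T\seq[k]$,
\begin{align}
w_x(S\cup T)+w_x(S\cap T)&\le w_x(S)+w_x(T)+\log_q8^k,\label{eq:sub}\\
w_x(S\cup T)&\le w_x(S)+|T|+\log_q8^k.\label{eq:lip}
\end{align}
\end{lemma}
\begin{proof}
Let $x\in\mc F$ be uniformly random. Summing over the values of $x_{S\cup T}$, we get
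\[
\mathbb E\,\frac{\mu(x_S)\mu(x_T)}{\mu(x_{S\cup T})\mu(x_{S\cap T})}\le1,\qquad
\mathbb E\,\frac{\mu(x_S)}{\mu(x_{S\cup T})}\le q^{|T|}.
\]
Now apply Markov's inequality and a union bound over the $4^k$ pairs $S,T$.
\end{proof}

We next transfer Theorem~\ref{thm:atoms} to the functions $w_x$. If $\Pi$ is a collection of disjoint blocks, we write $Y^\Pi$ for the union of $Y$ and all blocks that meet $Y$.

\begin{lemma}\label{lem:typical}
At least half of the words $x\in\mc F$ satisfy \eqref{eq:sub}, \eqref{eq:lip} and the following. For every $S\seq[k]$ there are a divisor $g$ of $M$, a set $Z\seq[k]\sm S$, and a partition $\Pi$ of $[k]\sm(S\cup Z)$ into blocks of size $g$, such that
\begin{enumerate}[(a)]
\item $w_x(S\cup Z)\le w_x(S)+o(k)$;
\item $w_x(Y^\Pi)\le w_x(Y)+o(k)$ for every $Y\supseteq S$;
\item for every multiple $c$ of $g$, some $y\in\mc F$ agrees with $x$ exactly on a set $T\supseteq S$ with $k-|T|\equiv c\pmod M$ and $w_x(T)\le w_x(S)+o(k)$.
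\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to prove this with $2\eta k$ in place of $o(k)$, for each fixed $\eta\in(0,1]$ and all large $k$. We can then let $\eta$ tend to $0$ slowly.

Fix $S$. Let $E(x)$ be the set of residues $c$ modulo $M$ for which a word $y$ as in (c) exists. For a set $E$ of residues, let $\mc B$ consist of the words that satisfy \eqref{eq:sub}, \eqref{eq:lip} and $E(x)=E$, but admit no suitable $g,Z,\Pi$. We show that $|\mc B|<4^{-k}|\mc F|$. A union bound over $S$ and $E$ then finishes the proof.

Suppose that $|\mc B|\ge4^{-k}|\mc F|$. Then $\mc B$ occupies a proportion at least $4^{-k}$ of some nonempty fibre $\mc F_z=\{x\in\mc F:x_S=z\}$. Identify a word $x$ of this fibre with the set $\{(u,x_u):u\notin S\}$, and apply Theorem~\ref{thm:atoms} to $\mc B\cap\mc F_z$. We obtain $g$ and $\mc B'$ with $|\mc B'|\ge4^{-k}q^{-\eta k}|\mc F_z|$. Let $Z$ be the set of coordinates of the core.

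The words of $\mc B'$ agree on $S\cup Z$, so (a) holds for all of them, with error $\eta k+o(k)$. By \eqref{eq:lip}, the pairs in Theorem~\ref{thm:atoms}(ii) then show that $E$ contains all multiples of $g$. So (c) also holds for all words of $\mc B'$.

Put $\tau=4^{-k}|\mc B'|/|\mc F_z|$. For a given $Y\supseteq S$, at most $\tau|\mc F_z|=4^{-k}|\mc B'|$ words $x\in\mc B'$ violate the inequality
\[
|\{y\in\mc B':y_Y=x_Y\}|\ge\tau\,|\{y\in\mc F:y_Y=x_Y\}|.
\]
So some $x\in\mc B'$ satisfies it for all $Y\supseteq S$. Obtain $\Pi$ by cutting the coordinate sets of the atoms of $x$ into blocks of size $g$. A word of $\mc B'$ that agrees with $x$ on $Y$ also agrees with it on $Y^\Pi$. Hence $\mu(x_{Y^\Pi})\ge\tau\mu(x_Y)$, which gives (b). This contradicts $x\in\mc B$.
\end{proof}

Call the words of Lemma~\ref{lem:typical} \emph{typical}. For the rest of this section, fix a typical word $x$ and write $w=w_x$.

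\begin{definition}
A set $S\seq[k]$ is \emph{closed} if $w(S\cup Y)\ge w(S)+\eps|Y|-o(k)$ for every $Y\seq[k]\sm S$.
\end{definition}

Define
\[
f(S)=\min_{T\supseteq S}\big(w(T)-\eps|T|\big),
\]
and let $\overline S$ be a set $T$ attaining the minimum. Then $\overline S$ is closed, with no error term, and $f(\overline S)=f(S)$. The function $f$ is monotone, $f(\varnothing)\le0$, and $f([k])=r-\eps k$. Applying \eqref{eq:sub} to $\overline S,\overline T$ and \eqref{eq:lip} to $\overline S,T$, we see that $f$ satisfies both inequalities as well.

\begin{lemma}\label{lem:meet}
The intersection of two closed sets is closed.
\end{lemma}
\begin{proof}
Let $S,T$ be closed, and let $Y$ be disjoint from $X=S\cap T$. Put $Y_1=Y\cap S$ and $Y_2=Y\sm S$. By \eqref{eq:sub},
\begin{align*}
w(X\cup Y_1)-w(X)&\ge w(T\cup Y_1)-w(T)-o(k)\ge\eps|Y_1|-o(k),\\
w(X\cup Y)-w(X\cup Y_1)&\ge w(S\cup Y_2)-w(S)-o(k)\ge\eps|Y_2|-o(k).\qedhere
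\end{align*}
\end{proof}

Every closed set used below is an intersection of $O(1)$ sets of the form $\overline S$. So the error terms remain uniformly $o(k)$.

For $V\seq G\seq[k]$, a \emph{basis of $G$ over $V$} is a set $A\seq G\sm V$ that maximizes $f(V\cup A)-\eps\beta|A|/k$.

\begin{lemma}\label{lem:basis}
A basis $A$ of $G$ over $V$ has the following properties.
\begin{enumerate}[(i)]
\item $f(V\cup A)\ge f(G)-\eps\beta$, and $|A|\ge f(G)-\eps\beta-|V|-o(k)$.
\item Let $Y\seq A$ and $X=V\cup(A\sm Y)$. If $H\supseteq X$ and $f(H)\le f(X)+o(k)$, then $|H\cap Y|=o(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), compare $A$ with $G\sm V$, and then use $f(V\cup A)\le|V|+|A|+o(k)$.

For (ii), put $Y'=H\cap Y$ and $X'=V\cup(A\sm Y')$. The sets $X\cup Y'\seq H$ and $X'$ have intersection $X$ and union $V\cup A$. By \eqref{eq:sub} for $f$, we get $f(V\cup A)\le f(X')+o(k)$. On the other hand, the maximality of $A$ gives $f(V\cup A)\ge f(X')+\eps\beta|Y'|/k$, and $\eps\beta/k$ is a positive constant.
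\end{proof}

\section{Upper bound via chains of closed sets}\label{sec:upper}

\subsection{A long chain with short steps}

We first find, for each typical word, the sets of coordinates on which the distances will be built.

\begin{proposition}\label{prop:chain}
For every typical word $x$ there are a divisor $g$ of $M$, closed sets $S_0\supseteq\dots\supseteq S_h$ with $h=O(1)$, and disjoint sets $V_1,\ldots,V_\ell\seq S_h$, such that
\begin{enumerate}[(i)]
\item $S_0\sm V_i$ is closed and $\eps\beta-o(k)\le|V_i|\le\beta$ for every $i$;
\item $|S_{j-1}\sm S_j|\le\beta$ for every $j$, and $|S_0\sm S_h|\ge g(r-9\eps k)$;
\item for every residue $c$ modulo $M$ that is divisible by $g$, some $y\in\mc F$ agrees with $x$ exactly on a set $T_c\supseteq S_0$ with $|T_c\sm S_0|=o(k)$ and $k-|T_c|\equiv c\pmod M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the sets $V_i$.}
We maintain a closed set $G$, initially $[k]$. Let $V\seq G$ be the union of the sets $V_i$ found so far, so that $|V|\le\ell\beta=\eps k$. Take a basis $A$ of $G$ over $V$ and a set $Y\seq A$ of size $\lceil\eps\beta\rceil$. Put $H=\overline{V\cup(A\sm Y)}$.

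If $|G\sm H|\le\beta$, take $G\sm H$ as the next set $V_i$. It is disjoint from $V$, and by Lemma~\ref{lem:basis}(ii) it has at least $\eps\beta-o(k)$ elements. If $|G\sm H|>\beta$, replace $G$ by $G\cap H$. Since $H\supseteq V$, all sets $G\sm V_i$ remain closed, by Lemma~\ref{lem:meet}.

By Lemma~\ref{lem:basis}(i) and \eqref{eq:lip}, a replacement decreases $f(G)$ by at most $2\eps\beta+o(k)$. There are at most $k/\beta=O(1)$ replacements. Hence $f(G)\ge r-3\eps k-o(k)$ at all times, and every basis considered satisfies
\begin{equation}\label{eq:A}
|A|\ge r-5\eps k .
\end{equation}
In particular, $Y$ can always be chosen. We stop once $\ell$ sets have been found.

\medskip\noindent\emph{Step 2: short steps.}
Take one more basis $A$ of $G$ over $V$; it also satisfies \eqref{eq:A}. Split it into $N=\lceil\ell/\eps^2\rceil$ parts $A_1,\ldots,A_N$ of size at most $\lceil k/N\rceil$. Put $H_j=\overline{V\cup(A\sm A_j)}$.

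While some $j$ has $|G\sm H_j|>\beta$, replace $G$ by $G\cap H_j$ and discard $j$. At most $k/\beta\le\eps N$ indices are discarded. Let $I$ be the set of the remaining ones. For $j\in I$, put
\[
W_j=G\sm H_j,\qquad P_j=W_j\sm\bigcup_{i\in I\sm\{j\}}W_i .
\]
Then $|W_j|\le\beta$ and $A_j\seq G$.

Let $K=\lfloor\eps N\rfloor$. From now on, $J$ denotes a subset of $I$ with $1\le|J|\le K$. The set $G_J=G\cap\bigcap_{j\in J}H_j$ is closed. Lemma~\ref{lem:typical}, applied to $G_J$, gives a number $g_J$ and a partition $\Pi_J$. Choose $J^*$ with the smallest value of $g_J$, and put
\[
g=g_{J^*},\qquad S_0=G_{J^*}.
\]
Obtain $S_1,\ldots,S_h$ by intersecting $S_0$ with the sets $H_j$, $j\in I\sm J^*$, one after another.

All $H_j$ contain $V$, so (i) holds and $V\seq S_h$. Property (iii) follows from Lemma~\ref{lem:typical}(c), because $S_0$ is closed. Each step of the chain removes at most $\beta$ points. It remains to bound $|S_0\sm S_h|$ from below.

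\medskip\noindent\emph{Step 3: the length of the chain.}
Say that a set \emph{cuts} a block if it contains some but not all of its points. By parts (a) and (b) of Lemma~\ref{lem:typical} and the definition of a closed set,
\begin{equation}\label{eq:cut}
\begin{gathered}
\Pi_J\text{ covers all but $o(k)$ points outside $G_J$, and}\\
\text{a closed set containing $G_J$ cuts only $o(k)$ of its blocks.}
\end{gathered}
\end{equation}

Fix $j\in I$. By Lemma~\ref{lem:basis}(ii) and \eqref{eq:cut}, all but $o(k)$ points $u\in A_j$ have the following two properties. First, $u\notin H_j$. Second, for every $J\ni j$, the point $u$ lies in a block $\Pi_J(u)$ of $\Pi_J$ that is cut neither by $G$ nor by any $H_i$ with $i\in J$. Discard the other points. For the remaining ones,
\begin{equation}\label{eq:blocks}
\Pi_J(u)\seq W_j,\qquad \Pi_J(u)\cap W_i=\varnothing\quad\text{for }i\in J\sm\{j\}.
\end{equation}
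Put $P(u)=\bigcup_{J\ni j}\Pi_J(u)$.

We claim that the sets $P(u)$ become pairwise disjoint after discarding $o(k)$ further points. Join $u\ne u'$ if $P(u)\cap P(u')\neq\varnothing$, and take a maximal matching in this graph. Let $Y$ contain one end of each of its edges. It suffices to show that $|Y|=o(k)$.

Put $X=V\cup(A\sm Y)$ and $H=\overline{H_j\cup X}$. The set $H_j\cap X$ contains $V\cup(A\sm A_j)$, so $f(H_j\cap X)=f(H_j)$. By \eqref{eq:sub} for $f$, we get $f(H)\le f(X)+o(k)$. Lemma~\ref{lem:basis}(ii) now gives $|H\cap Y|=o(k)$.

Consider an edge $uu'$ of the matching with $u\in Y\sm H$. We have $u'\in H$, and some blocks $\Pi_J(u)$ and $\Pi_{J'}(u')$ intersect. So $H$ cuts one of these two blocks. But $H$ is closed and contains every $G_J$ with $j\in J$, and each block has at most $M$ points. By \eqref{eq:cut} there are only $o(k)$ such edges, which proves the claim.

The sets $P(u)$ are now disjoint subsets of $W_j$, so at most $\beta/K$ of them have $K$ or more points. Let $|P(u)|<K$. For each $v\in P(u)\sm P_j$, choose an index $i\in I\sm\{j\}$ with $v\in W_i$. Let $J$ consist of these indices together with $j$. Then $|J|\le K$, and \eqref{eq:blocks} gives $\Pi_J(u)\seq P_j$. Since $|\Pi_J(u)|=g_J\ge g$, we conclude that
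\[
|P_j|\ge g\big(|A_j|-\beta/K-o(k)\big).
\]

The sets $P_j$ with $j\in I\sm J^*$ are disjoint and lie in $S_0\sm S_h$. At most $2\eps N$ indices lie outside $I\sm J^*$, and $N\beta/K\le2\beta/\eps\le\eps k$. Summing over $j$ and using \eqref{eq:A}, we obtain $|S_0\sm S_h|\ge g(r-8\eps k-o(k))$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:codes}}

There are $2^{O(k)}$ possibilities for the number $g$, the sets $S_j$, $V_i$, $T_c$, and the integers $\lfloor w_x(T_c)\rfloor$. So a set $\mc G$ of at least $2^{-O(k)}|\mc F|$ typical words shares all these data. Fix a residue $c$ modulo $M$ that is divisible by $g$, and write $T=T_c$. For $\mc P\seq[q]^T$, put $\mu(\mc P)=\sum_{p\in\mc P}\mu(p)$.

\medskip\noindent\emph{Removing the coordinates outside $T$.}
For each $u\notin T$, colour every symbol of $[q]$ red or blue, independently at random. Call $x\in\mc G$ \emph{successful} if, outside $T$, all symbols of $x$ are red and all symbols of its partner $y$ from Proposition~\ref{prop:chain}(iii) are blue. This has probability at least $4^{-k}$. Fix a colouring for which at least $4^{-k}|\mc G|$ words are successful, and let $\mc P_0$ be the set of their restrictions to $T$.

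Then $\mu(\mc P_0)\ge2^{-O(k)}$, and the values $\mu(p)$ for $p\in\mc P_0$ are within a factor $q$ of each other. Every $p\in\mc P_0$ extends to a word of $\mc F$ that is red outside $T$, and to one that is blue outside $T$. Hence
\begin{equation}\label{eq:lift}
k-|T|+\dist(p,p')\ \text{ is a distance in $\mc F$ for all }p,p'\in\mc P_0 .
\end{equation}

\medskip\noindent\emph{Fine adjustments.}
We construct $\mc P_0\supseteq\mc P_1\supseteq\dots\supseteq\mc P_\ell$ with $\mu(\mc P_i)\ge2^{-O(k)}$, and sets $D_i\seq[0,\beta]$ with $0\in D_i$ and $|D_i|\ge\sigma\beta$. They will have the following property: for every $p\in\mc P_i$ and $t\in D_i$, some word of $\mc P_{i-1}$ is at distance $t$ from $p$ and differs from it only inside $V_i$.

The set $S_0\sm V_i$ is closed and $|T\sm S_0|=o(k)$. By \eqref{eq:lip}, every $x\in\mc G$ therefore satisfies
\[
w_x(T)-w_x(T\sm V_i)\ge\eps|V_i|-o(k).
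\]
Split $\mc P_{i-1}$ into fibres according to the restriction $z$ to $T\sm V_i$. Each word in the fibre of $z$ has $\mu(p)\le q^{-\eps|V_i|+o(k)}\mu(z)$. Let $D(p)$ be the set of distances from $p$ within its fibre, including $0$. By Lemma~\ref{lem:delsarte}, the words with $|D(p)|\le\eps|V_i|/2$ have total measure at most
\[
2^kq^{-\eps|V_i|/2+o(k)}=q^{-\Omega(k)}\le\tfrac12\mu(\mc P_{i-1}).
\]
The other words have $|D(p)|\ge\sigma\beta$. There are at most $2^k$ possible sets $D(p)$. Let $D_i$ be the one carried by the largest measure of these words, and let $\mc P_i$ consist of those with $D(p)=D_i$.

By Corollary~\ref{cor:lev}, the sum $D_1+\dots+D_\ell$ contains all multiples of $M$ in an interval $I\seq[0,\eps k]$ of length $2\beta$.

\medskip\noindent\emph{Coarse adjustments.}
Fix $j\in\{0,\ldots,h\}$. For some $z\in[q]^{S_j}$, the words of $\mc P_\ell$ that restrict to $z$ have measure at least $2^{-O(k)}\mu(z)$. Apply Theorem~\ref{thm:atoms} to these words, restricted to $T\sm S_j$. Let $\eta$ tend to $0$ so slowly that the constant $C$ is $o(k)$.

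The measures of single words are within a factor $q$, so the resulting subfamily has measure at least $q^{-o(k)}\mu(z)$. Let $Z$ be the set of coordinates of its core. Then $w_x(S_j\cup Z)\le w_x(S_j)+o(k)$ for the corresponding words $x\in\mc G$. Since $S_j$ is closed, $|Z|=o(k)$. Theorem~\ref{thm:atoms}(ii), with residue $0$, gives $p,p'\in\mc P_\ell$ that agree on $S_j$ and whose distance $e_j$ satisfies
\[
M\mid e_j,\qquad e_j=|S_0\sm S_j|+o(k).
\]

\medskip\noindent\emph{Conclusion.}
Take any $t_i\in D_i$ for $i\in[\ell]$. Starting from $p$, change $t_\ell$ coordinates in $V_\ell$ to reach $\mc P_{\ell-1}$, then change $t_{\ell-1}$ coordinates in $V_{\ell-1}$, and so on. The sets $V_i$ are disjoint and lie in $S_j$. So we end at a word of $\mc P_0$ whose distance from $p'$ is $e_j+t_1+\dots+t_\ell$.

By \eqref{eq:lift}, every integer congruent to $c$ modulo $M$ in the interval $k-|T|+e_j+I$ is a distance in $\mc F$. Consecutive values of $e_j$ differ by at most $\beta+o(k)$, so consecutive intervals overlap. Together they cover an interval of the form
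\[
\big[\,k-|S_0|+\eps k+o(k),\ \ k-|S_h|-o(k)\,\big],
\]
which can be chosen independently of $c$. Hence all multiples of $g$ in this interval are distances in $\mc F$. By Proposition~\ref{prop:chain}(ii), there are at least $r-10\eps k-o(k)\ge r-11\eps k$ of them. This contradicts the choice of $\mc F$. \qed

\section{Conjecture of Brakensiek, Gopi and Guruswami}\label{sec:bgg}

A multilinear integer polynomial \emph{represents NAND modulo $M$} if the all-ones vector is its only zero modulo $M$ on the Boolean cube. Its \emph{covering number} is the least number of its monomials that together contain all its variables. The conjecture in~\cite{BGG} states that such a polynomial with $n$ monomials has covering number at most $n^{o(1)}$ for every fixed $M$.

Theorem~\ref{thm:mod} implies this statement, as noted in~\cite{BGG}. Indeed, reduce the coefficients into $[M]$, and let $U$ contain each monomial with multiplicity equal to its coefficient. For each Boolean vector, the monomials equal to $1$ at that vector form a flat. The rank of this closure system is the covering number.

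We deduce Theorem~\ref{thm:mod} from a weighted statement. The last step of its proof uses the periodicity of symmetric polynomials, as in~\cite{BBR}.

\begin{proposition}\label{prop:weights}
Fix distinct primes $p_1,\ldots,p_h$ and $\eps>0$, and let $\kappa$ be large. Let $\mc M$ be a closure system on a $\kappa$-element set $U$, and let $\omega_j\colon U\to\mathbb F_{p_j}$ for $j\in[h]$. Suppose that $\omega_j(F)\in\{0,1\}$ for every flat $F$ and every $j$, and that $U$ is the only flat on which all $\omega_j$ equal $1$. Then $\rk(\mc M)\le\kappa^\eps$.
\end{proposition}

\begin{proof}
Put $t=\lceil\kappa^{\eps/2}\rceil$, $\nu=1/(40h)$ and $\Delta=\lceil8/\eps\rceil$. Call a class $P$ \emph{$j$-odd} if $\omega_j(P)\ne0$, and let $N_j(X)$ be the number of $j$-odd classes over $X$. This number cannot increase when $X$ grows.

Start with $X=\varnothing$. While there are $j$ and a set $Y$ with $|Y|\le ht$ and $N_j(X\cup Y)<(1-\nu)N_j(X)$, add $Y$ to $X$. The process stops with $|X|=O(t\log\kappa)$. Call $j$ \emph{active} if $N_j(X)>0$. If $j$ is inactive, then $\omega_j(F)=\omega_j(U)=1$ for every flat $F\supseteq X$.

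\medskip\noindent\emph{Sampling.}
For each active $j$, take $t$ independent \emph{samples of type $j$}. Each is a point of a uniformly random $j$-odd class over $X$. For a sample $b$, let $H_b$ be the closure of $X$ together with all the other samples. A sample $b$ of type $j$ is \emph{isolated} if $b\notin H_b$ and its class over $H_b$ contains only one $j$-odd class over $X$.

There are at least $(1-\nu)N_j(X)$ classes over $H_b$ that are $j$-odd, and each contains a $j$-odd class over $X$. So at least $(1-2\nu)N_j(X)$ of them contain exactly one. Thus a sample fails to be isolated with probability at most $2\nu$. Fix an outcome in which at most $2\nu ht=t/20$ samples fail.

Keep each isolated sample independently with probability $t^{-1/2}$. Let $B$ be the set of kept samples, let $B_j$ consist of those of type $j$, and put $G=\cl(X\cup B)$. If $u\in G$, then every sample $b$ with $u\notin H_b$ was kept. For a point $u$ with more than $\Delta$ such samples, this has probability at most $t^{-\Delta/2}\le\kappa^{-2}$. So we can fix $B$ such that $|B_j|\ge\sqrt t/4$ for every active $j$, and every point of $G$ lies outside at most $\Delta$ of the flats $H_b$.

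\medskip\noindent\emph{Correcting one prime at a time.}
We construct flats $G=F_0\supseteq F_1\supseteq\dots\supseteq F_h$ such that $F_j$ contains $X$ and all $B_i$ with $i>j$, and $\omega_i(F_j)=1$ for all $i\le j$. Let $F=F_{j-1}$. If $\omega_j(F)=1$, put $F_j=F$. Otherwise $\omega_j(F)=0$ and $j$ is active.

Let $b\in B_j$, and let $P$ be its class over $H_b$. The set $P\cap F$ is a union of classes over $X$, exactly one of which is $j$-odd. By Lemma~\ref{lem:class}, there is a flat $Q_b\supseteq H_b$ such that $V_b=F\sm Q_b$ has $\omega_j(V_b)\ne0$. Since $\omega_j$ takes only the values $0$ and $1$ on flats, $\omega_j(V_b)=-1$. No point lies in more than $\Delta$ of the sets $V_b$.

Choose a constant $m\ge\Delta$ with $m\equiv1\pmod{p_j^\Delta}$ and $m\equiv0\pmod{p_i^\Delta}$ for all $i<j$. By Ramsey's theorem, there is an $m$-element set $I\seq B_j$ with the following property. For $J\seq I$ with $1\le|J|\le\Delta$, the value $\omega_i(\bigcap_{b\in J}V_b)$ depends only on $i$ and $|J|$. Denote it by $\gamma_{i,|J|}$. By inclusion--exclusion,
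\[
\omega_i\Big(\bigcup_{b\in I}V_b\Big)=\sum_{s=1}^{\Delta}(-1)^{s-1}\binom ms\gamma_{i,s}.
\]
By Lucas' theorem, this sum equals $0$ for $i<j$, and it equals $\gamma_{j,1}=-1$ for $i=j$. So $F_j=F\cap\bigcap_{b\in I}Q_b$ has the required weights. It contains $X$ and the later sets $B_i$, because each of these $H_b$ does.

All $\omega_j$ equal $1$ on $F_h$, so $F_h=U$. Hence $G=U$ and $\rk(\mc M)\le|X|+ht\le\kappa^\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
Write $M=a_1\cdots a_h$, where the $a_j$ are powers of distinct primes $p_j$. Modulo $p_j$, the polynomial $\binom{y-1}{a_j-1}$ has period $a_j$ in $y$. It equals $1$ if $a_j\mid y$, and $0$ otherwise. There are integers $c_{j,i}$ such that
\[
\binom{k-z-1}{a_j-1}=\sum_{i<M}c_{j,i}\binom zi\qquad\text{for all }z.
\]

For $F\seq U$, let $\widehat F$ be the family of all subsets of $F$ with fewer than $M$ elements. The sets $\widehat F$ with $F\in\mc M$ form a closure system on $\widehat U$. Its rank is at least $\rk(\mc M)/M$, and $|\widehat U|\le(k+1)^M$. For $S\in\widehat U$, put $\omega_j(S)=c_{j,|S|}\bmod p_j$. Then $\omega_j(\widehat F)$ equals $1$ if $|F|\equiv k\pmod{a_j}$, and $0$ otherwise.

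Proposition~\ref{prop:weights} gives $\rk(\mc M)\le M(k+1)^{M\eps}$ for every $\eps>0$ and all large $k$. The statement about $\alpha(k,L)$ follows from F\"uredi's bound $\alpha(k,L)\le\rk(k,L)$.
\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

\subsection{The error term}

Theorem~\ref{thm:main} gives the leading term of the exponent when $\ap(k,L)$ is linear in $k$. Otherwise it shows only that the exponent is $o(k)$. An error term of order at least $\sqrt k$ is unavoidable, as the following example shows.

Let $k=h^2$, and let $L$ consist of the squares smaller than $k$. Let $X$ range over the transversals of $h$ disjoint sets of size $Q$. The sets $X\times X$ form a $(k,L)$-system on $n=kQ^2$ points, of size $(n/k)^{\sqrt k/2}$. However, $\ap(k,L)\le3$, since no four distinct squares form an arithmetic progression.

\begin{conjecture}
For all $L$ we have $\alpha(k,L)\le\ap(k,L)+k^{1/2+o(1)}$.
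\end{conjecture}

\subsection{The range of $n$}

The factor $(\log k)^C$ enters only through Theorem~\ref{thm:spread}, in the proof of Claim~\ref{cl:kernels}. All other steps need only that $q$ is large.

\begin{conjecture}
Theorem~\ref{thm:main} holds for all $k\ge C$ and $n\ge Ck$, with a suitable $C=C(\eps)$.
\end{conjecture}

\subsection{Composite moduli}

Because of the use of Ramsey's theorem, the $o(1)$ term in Theorem~\ref{thm:mod} decays very slowly. If $M$ has $h$ distinct prime factors, the rank can be of order $(\log k/\log\log k)^{h-1}$; see~\cite{BGG}. Is it always bounded by a power of $\log k$?

\end{document}
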